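\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Sp}{{\mathbb{S}^2}}
\newcommand{\cd}{{\,\cdot\,}}
\newcommand{\db}{{\bar\partial}}
\newcommand{\gf}{{\mathfrak{g}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cR}{{\mathcal{R}}}

\title[Strauss conjecture for self-gravitating fields]
{The Strauss conjecture for the Einstein--scalar field equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

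\begin{document}

\begin{abstract}
We show that the Strauss exponent $1+\sqrt2$ is the critical power for the
Einstein equations coupled to a massless, self-interacting scalar field. If the
potential vanishes to order $p+1$ with $p>1+\sqrt2$, then Minkowski space is
globally stable. No symmetry, compact support, or sign condition is required.
For $2\le p\le 1+\sqrt2$ and the nonlinearity $|\phi|^p$, there are arbitrarily
small data whose developments do not disperse. Because the nonlinearity is
rough, the stability proof uses only two vector fields. It couples ghost
weighted energy estimates to a weighted $L^2$ bound that exploits the
divergence form of the scalar wave equation.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Strauss conjecture for a scalar field that generates
the space-time on which it propagates. In $1+3$ dimensions, we study
\begin{equation}\label{main}
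\begin{cases}
\operatorname{Ric}(g)=d\phi\otimes d\phi+V(\phi)\,g,\\
\Box_g\phi=F(\phi),\qquad F=-V'.
\end{cases}
\end{equation}
The wave operator $\Box_g$ is signed so that it equals
$\Box=\partial_t^2-\Delta$ for the Minkowski metric
$m=\operatorname{diag}(-1,1,1,1)$. The potential $V\in C^3(\R)$ satisfies
$V(0)=0$ and
\begin{equation}\label{Fp}
\sum_{0\le j\le2}|\phi|^j|F^{(j)}(\phi)|\lesssim|\phi|^p,\qquad |\phi|\le1.
\end{equation}
The models are $F=|\phi|^p$ and $F=\pm|\phi|^{p-1}\phi$.

The data on $\R^3$ consist of a metric $g_{(0)}$, a second fundamental form
$k_{(0)}$, the field $\phi_{(0)}$, and its normal derivative $\phi_{(1)}$. They
are always assumed to solve the constraint equations. Fix a smooth
nondecreasing $\chi$ that is $0$ on $[0,\frac14]$ and $1$ on
$[\frac12,\infty)$, and let $g_M=(1+2M\chi(r)/r)\,dx^2$, where $r=|x|$. Our
smallness condition is
\begin{equation}\label{data}
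|M|+\sum_{j\le3}\|\la r\ra^{j}\nabla^j(g_{(0)}-g_M,\phi_{(0)})\|_{L^2}
+\sum_{j\le2}\|\la r\ra^{j+1}\nabla^j(k_{(0)},\phi_{(1)})\|_{L^2}\le\varepsilon .
\end{equation}

Without gravity, \eqref{main} reduces to $\Box\phi=F(\phi)$. It was shown in
\cite{John} that small solutions are then global if $p>1+\sqrt2$ and can blow
up if $p<1+\sqrt2$. Blow up at the critical power is due to \cite{Schaeffer}.
The Strauss conjecture is the corresponding statement in general dimension; see
\cite{GLS}, \cite{Sideris}. The same exponent governs global existence on many
prescribed backgrounds, including nontrapping exterior domains \cite{HMSSZ},
slowly rotating Kerr black holes \cite{LMSTW}, and asymptotically flat
space-times with local energy decay \cite{MW}. Most recently, \cite{AMW}
treated scattering damping of any size, using only weighted $L^2$ estimates and
two vector fields.

Less is known when the metric is an unknown; see \cite{DR} for a discussion of
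this problem. Minkowski space is stable in vacuum \cite{CK}, \cite{Bieri}, for
$V=0$ \cite{LR}, and for massive fields \cite{LM}, \cite{IP}. A recent survey
is \cite{Shen}. For massless power potentials, the results of which we are
aware assume spherical symmetry and do not reach the Strauss exponent. See
\cite{Chae}, which treats potentials of at least fourth order, and \cite{LiuZ}
together with its references. Our main result removes the symmetry and covers
every supercritical power. It is convenient to pose the data at $t=1$.

\begin{theorem}\label{thm1}
Suppose that \eqref{Fp} holds with $p>1+\sqrt2$, and let $\kappa>0$. If the
data satisfy \eqref{data} with $\varepsilon$ sufficiently small, then
\eqref{main} has a solution on $[1,\infty)\times\R^3$, in harmonic coordinates,
that is future causally geodesically complete. Moreover,
\[
|g-m|+\la t-r\ra^{\frac12}|\partial(g,\phi)|+\la t-r\ra^{\frac1p}|\phi|
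\lesssim\varepsilon\,(t+r)^{-1+\kappa}.
\]
\end{theorem}

The range of $p$ is sharp, even in spherical symmetry. There we may use the
Bondi coordinates of \cite{Chr},
\begin{equation}\label{bondi}
g=-ab\,du^2-2a\,du\,dr+r^2d\omega^2 ,
\end{equation}
where $r$ is the area radius and $u$ is constant on outgoing cones. We
normalize $u$ to be proper time at the center, with $u=2$ where the center
meets the initial slice. Given a small constant $c_0>0$, we say that a solution
\emph{remains in the weak field regime} if these coordinates exist for all
$u,r\ge0$ and
\begin{equation}\label{weak}
\tfrac12\le a,b\le2,\qquad|\phi|\le c_0 .
\end{equation}
It \emph{disperses} if, in addition,
\begin{equation}\label{disperse}
\lim_{u\to\infty}\sup_r\,(|a-1|+|b-1|)=0,\qquad\lim_{u+r\to\infty}\phi=0 .
\end{equation}
The spherically symmetric solutions of Theorem \ref{thm1} disperse, as we check
in Section \ref{sec_sharp}.

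\begin{theorem}\label{thm2}
Let $2\le p\le1+\sqrt2$. Suppose that $V\in C^3$, that $V(0)=V'(0)=0$, and that
$F(\phi)\gtrsim|\phi|^p$ for $|\phi|\le1$. Then there is $c_0>0$ so that, for
every $\varepsilon>0$, some smooth spherically symmetric data satisfying
\eqref{data} have a development that does not disperse. If $p<1+\sqrt2$, the
development does not even remain in the weak field regime.
\end{theorem}

In particular, for a smooth potential with $V(0)=V'(0)=V''(0)=0$, Minkowski
space is stable precisely when $V'''(0)=0$. Theorem \ref{thm2} is an
instability statement. We do not prove that a singularity forms, and at the
critical power we only rule out dispersion.

Two difficulties arise in Theorem \ref{thm1}. First, $F$ can only be
differentiated twice, whereas \cite{LR} commutes with at least six vector
fields. Second, the term $(g-m)\partial^2\phi$ in the scalar equation is of
size $t^{-2}$ near the light cone, which is much larger than $|\phi|^p$. A
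general source of that size produces only $t^{-1}$ decay inside the cone, and
this would require $p>3$.

For the first difficulty, we work with the gothic metric. The harmonic gauge
condition is then linear, and it commutes with Lie derivatives, which we use as
in \cite{LT}. The ghost weight of \cite{Alinhac}, \cite{LR} controls the worst
metric component at top order. The sharp pointwise bounds of \cite{LR} are
replaced by a second energy for the radiating components; related hierarchies
appear in \cite{HV}, \cite{Keir}. For the second difficulty, we use that the
offending term is a divergence. It can thus be handled at the level of $L^2$,
as in \cite{Lindblad}, with no loss of derivatives. The power nonlinearity is
handled in $\dot H^s$ through the trace lemma, following \cite{LiZhou},
\cite{Zhou}, \cite{FW}. Theorem \ref{thm2} is proved by a test function
argument in the spirit of \cite{MP}, \cite{ISW}.

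\section{Notation}

Throughout, $t\ge1$, $\omega=x/r$, and $\partial=(\partial_t,\nabla)$. We use
the weights
\[
\tau=t+r,\qquad\rho=1+|t-r|,\qquad\varpi=1+(r-t)_+ .
\]
With $\ell_\mu=\partial_\mu(r-t)=(-1,\omega)$, we decompose
\begin{equation}\label{split}
\partial_\mu=\db_\mu-\ell_\mu\partial_t,\qquad
\db=(0,\nabla+\omega\partial_t).
\end{equation}
For a tensor $H$, we write $H_{\ell\ell}=H^{\mu\nu}\ell_\mu\ell_\nu$ and
$H\cdot\partial^2=H^{\mu\nu}\partial_\mu\partial_\nu$. An unlabeled norm is
that of $L^2(\R^3)$ at fixed time.

The vector fields are
\[
Z=(\partial,\Omega,L,S),\qquad\Omega=x\times\nabla,\quad
L_j=t\partial_j+x_j\partial_t,\quad S=t\partial_t+r\partial_r ,
\]
and $|Z^{\le k}f|=\sum_{|I|\le k}|Z^If|$. They commute with $\Box$, except that
$[\Box,S]=2\Box$. Each $[Z,\partial]$ is a constant combination of derivatives,
and
\begin{equation}\label{Zgain}
\rho|\partial f|+\tau|\db f|\lesssim|Zf| .
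\end{equation}

Our unknown will be a pair $w=(h,\phi)$, where $h^{\alpha\beta}$ is a symmetric
tensor. On such pairs, $\hat Z$ denotes the Lie derivative if $Z\ne S$, while
$\hat S=S$ acts componentwise. We set $w_I=(h_I,\phi_I)=\hat Z^Iw$. Since
$\hat Z-Z$ is a constant matrix, $\sum_{|I|\le k}|w_I|\approx|Z^{\le k}w|$, and
the same is true with $\partial$ or $\db$ in front. If $\pi(\omega)$ is the
orthogonal projection of $\R^{1+3}$ onto the plane tangent to the sphere, we
let
\[
\Pi(h,\phi)=(\pi h\pi,\phi).
\]

Finally, we divide each time slice into \emph{cells} $\cC$. These are the ball
$\{r\le t/2\}$ and the shells $\{r_j\le r\le r_{j+1}\}$, where $r_0=t/2$ and
$r_{j+1}=r_j+\frac12(1+|t-r_j|)$. On a cell, $\tau$, $\rho$, and $\varpi$ are
constant up to bounded factors, and $|\cC|\approx\tau^2\rho$. We have
$\rho\approx\tau$ on the ball and $r\approx\tau$ on the shells. When a cell is
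fixed, we abbreviate
\[
[f]_k=\|Z^{\le k}f\|_{L^2(\cC)} .
\]

\section{The reduced equations}

Write $\gf^{\alpha\beta}=|g|^{1/2}g^{\alpha\beta}=m^{\alpha\beta}+H^{\alpha\beta}$,
where $|g|=|\det g|$. Harmonic coordinates are characterized by
\begin{equation}\label{gauge}
\partial_\alpha H^{\alpha\beta}=0 .
\end{equation}
In these coordinates, the Einstein equations take the Landau--Lifshitz form
\cite[Section 2.1]{Blanchet}
\begin{multline}\label{LL}
\gf\cdot\partial^2H^{\alpha\beta}=2|g|T^{\alpha\beta}
+\partial_\mu H^{\alpha\nu}\partial_\nu H^{\beta\mu}
+\tfrac12g^{\alpha\beta}g_{\mu\nu}\partial_\lambda H^{\mu\sigma}\partial_\sigma H^{\nu\lambda}
+g_{\mu\nu}g^{\lambda\sigma}\partial_\lambda H^{\alpha\mu}\partial_\sigma H^{\beta\nu}\\
-g_{\nu\sigma}\bigl(g^{\alpha\mu}\partial_\lambda H^{\beta\sigma}
+g^{\beta\mu}\partial_\lambda H^{\alpha\sigma}\bigr)\partial_\mu H^{\nu\lambda}\\
+\tfrac18(2g^{\alpha\mu}g^{\beta\nu}-g^{\alpha\beta}g^{\mu\nu})
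(2g_{\lambda\sigma}g_{\gamma\iota}-g_{\sigma\gamma}g_{\lambda\iota})
\partial_\mu H^{\lambda\iota}\partial_\nu H^{\sigma\gamma},
\end{multline}
where $T_{\alpha\beta}=\partial_\alpha\phi\partial_\beta\phi
-g_{\alpha\beta}(\frac12g^{\mu\nu}\partial_\mu\phi\partial_\nu\phi+V)$. Thus,
with $W=(H,\phi)$ and $P=\Box-H\cdot\partial^2$, the system \eqref{main}
becomes
\begin{equation}\label{reduced}
PW=N(H)(\partial W,\partial W)+\cF,\qquad
\cF=\bigl(2|g|g^{\alpha\beta}V(\phi),\,|g|^{\frac12}F(\phi)\bigr).
\end{equation}
Here $N(H)$ is symmetric, bilinear, and smooth in $H$, and $N_0=N(0)$ is
Lorentz equivariant. By \eqref{gauge}, the scalar equation may also be written
as
\begin{equation}\label{scalar}
\Box\phi=\partial_\mu(H^{\mu\nu}\partial_\nu\phi)+|g|^{\frac12}F(\phi).
\end{equation}

As in \cite{LR}, we subtract the contribution of the mass. The Schwarzschild
metric in harmonic coordinates corresponds to
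\[
H_M^{00}=1-\frac{(1+M/r)^3}{1-M/r},\qquad H_M^{0j}=0,\qquad
H_M^{ij}=-\frac{M^2}{r^2}\omega^i\omega^j .
\]
We let $B=\chi(r/t)H_M$, which satisfies
$|\partial^jZ^IB|\lesssim\varepsilon\tau^{-1-j}$, and we identify $B$ with
$(B,0)$. The unknown $w=(h,\phi)=W-B$ solves
\begin{equation}\label{weq}
Pw=N_0(\partial w,\partial w)+\cR_0+\cR_1+\cR_2+\cF,
\end{equation}
where
\begin{align*}
\cR_0&=N(B)(\partial B,\partial B)-\Box B+B\cdot\partial^2B,\\
\cR_1&=h\cdot\partial^2B+(N(H)-N(B))(\partial B,\partial B)+2N(H)(\partial B,\partial w),\\
\cR_2&=(N(H)-N_0)(\partial w,\partial w).
\end{align*}
Note that $\cR_0$ vanishes for $r\ge t/2$.

At $t=1$, we take zero shift and lapse $1-M\chi(r)/r$, and we let \eqref{gauge}
determine $\partial_tg_{0\alpha}$. Then $(w,\partial_tw)(1,\cd)$ is
$O(\varepsilon)$ in the norms of \eqref{data}. We use the standard local theory
\cite{HKM}, \cite{CB}. Its iteration is bounded in $H^3$ and contracts in
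$H^1$, so it differentiates $F$ only twice. It gives a unique solution
$w\in\bigcap_{j\le3}C^j([1,T_*);H^{3-j})$, which continues as long as these
norms are bounded and $|H|$ is small. The constraints propagate \eqref{gauge},
so that $(g,\phi)$ solves \eqref{main}.

For $p\ge\frac73$, \eqref{data} implies
$|\phi_{(0)}|^{p-1}\lesssim\la r\ra^{-2}$. The local theory therefore applies
uniformly after distant dyadic annuli are rescaled to unit size. By finite
speed of propagation, the norms $\|\la r\ra^j\partial^jw\|$, $j\le3$, are then
continuous on $[1,T_*)$ and are $O(\varepsilon)$ at $t=1$.

The next lemma contains the form of the weak null condition of \cite{LR} that
we need.

\begin{lemma}\label{lem_null}
Let $\beta_J=|\Pi\partial w_J|$. For $r>t/2$, we have
\begin{equation}\label{gaugeJ}
|\ell_\alpha\partial h_J^{\alpha\beta}|\lesssim|\db h_J|,
\end{equation}
\begin{equation}\label{null}
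N_0(\partial w_J,\partial w_K)=(\ell^\alpha\ell^\beta,0)\,O(\beta_J\beta_K)
+O\bigl(|\db w_J||\partial w_K|+|\partial w_J||\db w_K|\bigr),
\end{equation}
\begin{equation}\label{beta}
\rho|\partial_r\beta_J|+|\Omega\beta_J|\lesssim\sum_{|I|\le|J|+1}\beta_I .
\end{equation}
\end{lemma}

\begin{proof}
In this region $\partial_\alpha h^{\alpha\beta}=0$, and each $\hat Z$ preserves
this condition. So
$\ell_\alpha\partial_th_J^{\alpha\beta}=\db_\alpha h_J^{\alpha\beta}$, and
\eqref{split} gives \eqref{gaugeJ}.

To prove \eqref{null}, we set $g=m$ in the quadratic terms of \eqref{LL} and
polarize. Up to admissible errors, each $\partial_\mu$ may be replaced by
$-\ell_\mu\partial_t$. Terms that contain $\ell^\mu\ell_\mu$ vanish, and terms
in which $\ell$ is contracted with $\partial_th_J$ or $\partial_th_K$ are
admissible by \eqref{gaugeJ}. What remains is $\ell^\alpha\ell^\beta$ times a
combination of $\partial_t\phi_J\partial_t\phi_K$ and full contractions of
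$\partial_th_J\otimes\partial_th_K$ with $m\otimes m$. Now
$m_{\mu\nu}-\pi_{\mu\nu}$ is the symmetrized product of $\ell$ with a bounded
covector. Hence \eqref{gaugeJ} allows $m$ to be replaced by $\pi$, which yields
\eqref{null}.

Rotational invariance gives $|\Omega\beta_J|\le|\Pi\partial\hat\Omega w_J|$.
For the radial derivative, we use $\partial_r\Pi=0$ and
\[
(t-r)\partial_r=\tau^{-1}(t\,\omega^jL_j-rS).
\]
The matrix $\omega^j(L_j-\hat L_j)$ acts on one tensor index at a time, by a
map whose range is spanned by $(1,0)$ and $(0,\omega)$. It is thus annihilated
by $\Pi$, and \eqref{beta} follows.
\end{proof}

\section{Energy and weighted $L^2$ bounds}

This section collects the linear estimates. The first is a Hardy inequality, as
in \cite{LR}. For $f\in H^1(\R^3)$,
\begin{equation}\label{hardy}
\|\varpi\rho^{-1}f\|\lesssim\|\varpi\partial_rf\| .
\end{equation}
Indeed, $\partial_r(r^2\varpi^2\rho^{-1})\ge r^2\varpi^2\rho^{-2}$, so this
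follows from an integration by parts and the Schwarz inequality.

We next record the ghost weighted energy estimate, with a matrix included in
the multiplier.

\begin{lemma}\label{lem_energy}
Let $H\in C^1$ satisfy \eqref{gauge} and $|H|\ll1$. Let
$\vartheta=\vartheta(r-t)>0$ satisfy $0\le\vartheta'\lesssim\vartheta/\rho$.
Let $A(t,x)$ be a bounded, Lipschitz, nonnegative symmetric matrix, and put
$|\xi|_A^2=\la A\xi,\xi\ra$. Then, for vector valued $f$ with
$\vartheta^{1/2}\partial f\in C([1,T];L^2)$,
\begin{multline}\label{energy}
\int\vartheta|\partial f|_A^2\,dx\Big|_{t=T}
+\int_1^T\!\!\int\vartheta'|\db f|_A^2\,dx\,dt\\
\lesssim\int\vartheta|\partial f|_A^2\,dx\Big|_{t=1}
+\int_1^T\!\!\int\vartheta\bigl(|Pf|_A|\partial f|_A+e_1+e_2\bigr)\,dx\,dt,
\end{multline}
where
\begin{align*}
e_1&=(|\partial_tH_{\ell\ell}|+\rho^{-1}|H_{\ell\ell}|)|\partial f|_A^2
+(|\partial H|+\rho^{-1}|H|)|\db f|_A|\partial f|_A,\\
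e_2&=(|\partial_tA|+|\partial_rA|+|H||\nabla A|)|\partial f|^2
+|\nabla A||\db f||\partial f| .
\end{align*}
\end{lemma}

\begin{proof}
By mollification, we may assume that $f$ is smooth. The current
\[
J^\mu=-2\gf^{\mu\nu}\la A\partial_\nu f,\partial_tf\ra
+\delta^\mu_0\,\gf^{\alpha\beta}\la A\partial_\alpha f,\partial_\beta f\ra
\]
has $J^0\approx|\partial f|_A^2$. Using \eqref{gauge} and \eqref{split}, we
compute
\begin{align*}
\partial_\mu J^\mu&=2\la APf,\partial_tf\ra
+\partial_tH^{\alpha\beta}\la A\partial_\alpha f,\partial_\beta f\ra+O(e_2)
=2\la APf,\partial_tf\ra+O(e_1+e_2),\\
\ell_\mu J^\mu&=-|\db f|_A^2+O(\rho e_1).
\end{align*}
It remains to integrate
$\partial_\mu(\vartheta J^\mu)=\vartheta\partial_\mu J^\mu+\vartheta'\ell_\mu J^\mu$.
\end{proof}

The undifferentiated solution is estimated with the flat operator. We rely on
the trace inequalities
\begin{equation}\label{trace}
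r^{\frac32-\nu}\|f(r\cd)\|_{L^2(\Sp)}\lesssim\|f\|_{\dot H^\nu}
\quad(\tfrac12<\nu<\tfrac32),\qquad
r^{\frac12}\|f(r\cd)\|_{L^4(\Sp)}\lesssim\|f\|_{\dot H^1}.
\end{equation}
See \cite{LiZhou}, \cite{FW} for the first. The second follows from
$r^2\int_{\Sp}|f|^4d\omega\le4\|f\|_{L^6}^3\|\partial_rf\|$.

\begin{lemma}
Let $0<s<\frac12$ and $\delta>0$. Then
\begin{equation}\label{Hs}
\|v(T,\cd)\|_{\dot H^s}\lesssim\|v(1,\cd)\|_{H^1}+\|\la r\ra\partial_tv(1,\cd)\|
+\int_1^T\|\tau^{\frac12-s+\delta}\rho^{\frac12}\Box v\|\,dt .
\end{equation}
\end{lemma}

\begin{proof}
The dual of \eqref{trace} with $\nu=1-s$ and the bound
$\int_0^\infty\tau^{-2\delta}\rho^{-1}dr\lesssim1$ give
\[
\|f\|_{\dot H^{s-1}}\lesssim\int_0^\infty r^{\frac32-s}\|f(r\cd)\|_{L^2(\Sp)}\,dr
\lesssim\|\tau^{\frac12-s+\delta}\rho^{\frac12}f\| .
\]
Hardy's inequality and duality also give
$\|f\|_{\dot H^{s-1}}\lesssim\|\la r\ra f\|$. We insert these in the
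$\dot H^s\times\dot H^{s-1}$ energy inequality.
\end{proof}

The following is the estimate that we apply to \eqref{scalar}.

\begin{proposition}\label{prop_L2}
Let $0<s<\frac12$ and $\delta>0$. If $\Box v=f+\partial_\mu X^\mu$, then
\begin{multline}\label{L2}
\|\rho^{-s}v(T,\cd)\|\lesssim T^\delta\Bigl(\|v(1,\cd)\|_{H^1}
+\|\la r\ra(\partial_tv-X^0)(1,\cd)\|
+\int_1^T\|\tau^{\frac12-s+\delta}\rho^{\frac12}f\|\,dt\Bigr)\\
+\int_1^T\|(\varpi/\rho)^{\frac s2}X\|\,dt .
\end{multline}
\end{proposition}

\begin{proof}
We write $v=v_1+v_2$, where
\[
v_2(T)=\int_1^T\Bigl(\cos((T-t)\sqrt{-\Delta})X^0
+\frac{\sin((T-t)\sqrt{-\Delta})}{\sqrt{-\Delta}}\,\partial_jX^j\Bigr)dt
\]
solves $\Box v_2=\partial_\mu X^\mu$ with data $(0,X^0(1,\cd))$. Both
propagators are bounded on $L^2$ and have kernels supported in the light cone.
Since $\rho/\varpi=1+(t-r)_+$, the set $\{\rho/\varpi\le U\}$ contains its own
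past. So for $U\ge1$,
\[
\|v_2(T)\|_{L^2(\rho/\varpi\le U)}
\lesssim\int_1^T\|X\|_{L^2(\rho/\varpi\le U)}\,dt
\le U^{\frac s2}\int_1^T\|(\varpi/\rho)^{\frac s2}X\|\,dt .
\]
Multiplying by $U^{-s}$ and summing over dyadic $U$ bounds
$\|\rho^{-s}v_2(T)\|$.

To $v_1$ we apply \eqref{Hs}. It remains to show that
$\|\rho^{-s}\varphi\|\lesssim T^\delta\|\varphi\|_{\dot H^s}$ at time $T$. For
$r\ge2T$, this is Hardy's inequality. If $\varphi_j$ is the part of $\varphi$
at frequency $2^j$, then
$r^2\|\varphi_j(r\cd)\|_{L^2(\Sp)}^2\le2\|\varphi_j\|\|\nabla\varphi_j\|$.
Hence
\[
\|\varphi\|_{L^2(\rho\le U)}\lesssim\sum_j\min(1,2^jU)^{\frac12}\|\varphi_j\|
\lesssim U^s\|\varphi\|_{\dot H^s}.
\]
We sum over the $O(\log2T)$ dyadic values $1\le U\lesssim T$.
\end{proof}

\section{Decay estimates}

We use the following localized versions of the Klainerman--Sobolev inequality
\cite{Klainerman}.

\begin{proposition}
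On each cell $\cC$, we have
\begin{align}
\|f\|_{L^q(\cC)}&\lesssim(\tau^2\rho)^{\frac1q-\frac12}[f]_0^{1-\theta}[f]_1^\theta,
\qquad2\le q\le6,\quad\theta=\tfrac32-\tfrac3q,\label{Lq}\\
\|f\|_{L^\infty(\cC)}&\lesssim\tau^{-1}\rho^{-\frac12}[f]_1^{\frac12}[f]_2^{\frac12},\label{Linf}\\
[f_1f_2]_k&\lesssim\tau^{-1}\rho^{-\frac12}[f_1]_2[f_2]_k,\qquad k\le2.\label{prod}
\end{align}
Moreover, if $Z^{\le1}f\in H^1(\R^3)$, then
\begin{equation}\label{half}
|f|\lesssim\tau^{-\frac12}\|\nabla Z^{\le1}f\| .
\end{equation}
\end{proposition}

\begin{proof}
We rescale the ball to the unit ball and each shell to $[0,1]\times\Sp$. By
\eqref{Zgain}, derivatives of order $k\le2$ in the new variables are bounded by
$|Z^{\le k}f|$. Thus \eqref{Lq} and \eqref{Linf} are the Gagliardo--Nirenberg
and Agmon inequalities in three dimensions. The product rule, \eqref{Linf}, and
\eqref{Lq} with $q=4$ give \eqref{prod}.

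For $r\ge t/2$, \eqref{half} follows from $W^{1,4}(\Sp)\subset L^\infty$ and
\eqref{trace}. On the ball, the embedding $W^{1,6}\subset L^\infty$ gives
$|f|\lesssim t^{-1/2}\|Z^{\le1}f\|_{L^6}$, and we use
$\dot H^1\subset L^6$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Condition \eqref{Fp} becomes weaker as $p$ decreases, so we may assume that
$1+\sqrt2<p\le3$. We set $s=\frac12-\frac1p$ and note that
\[
p-2-\frac1p>0\iff p>1+\sqrt2 .
\]
We may therefore fix $\delta>0$ with
\begin{equation}\label{delta}
22\delta<p-2-\frac1p,\qquad\delta<\min(10^{-3},\kappa/7).
\end{equation}
With sums over $|I|\le2$, we abbreviate
\begin{gather*}
E^2=\sum\|\varpi\partial w_I\|^2,\qquad
D^2=\sum\|\varpi\rho^{-\frac12}\db w_I\|^2,\qquad
\tilde E=E+t^{\frac12}D,\\
G^2=\sum\int\chi(r/t)\varpi^2\rho^{-\frac12}|\Pi\partial w_I|^2\,dx,\qquad
Y=\|\rho^{-s}Z^{\le2}\phi\| .
\end{gather*}
Let $\eta=C_0\varepsilon$, and assume that
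\begin{equation}\label{boot}
E(t)\le\eta t^\delta,\qquad\int_1^tD^2\,dt'\le\eta^2t^{3\delta},\qquad
Y(t)\le\eta t^{7\delta}
\end{equation}
for $1\le t\le T<T_*$. We shall recover these bounds with $\eta/2$ in place of
$\eta$, provided that $C_0$ is large and then $\varepsilon$ is small. Implicit
constants may depend on $\delta$ but not on $C_0$, $\varepsilon$, or $T$.

On a cell, let $E_\cC=[\partial w]_2+\rho^{-1}[w]_2$. By \eqref{hardy},
\begin{equation}\label{cells}
\sum_\cC\varpi^2E_\cC^2\lesssim E^2 .
\end{equation}
From \eqref{Linf}, \eqref{half}, and \eqref{boot}, we obtain
\begin{equation}\label{ptwise}
|\partial w|+\rho^{-1}|w|\lesssim\tau^{-1}\rho^{-\frac12}E,\qquad
|Z^{\le1}w|\lesssim\tau^{-\frac12}E,\qquad
|Z^{\le1}W|\lesssim\eta\tau^{-\frac14}.
\end{equation}
The Schwarz inequality on dyadic time intervals also gives
\begin{equation}\label{Etilde}
\int_1^Tt^{-\frac{21}{20}}\tilde E\,dt\lesssim\eta .
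\end{equation}

\subsection{Multilinear estimates}
We start with the potential and the remainders in \eqref{weq}.

\begin{lemma}
We have
\begin{align}
\|\tau^{p-1}\rho^{\frac12}Z^{\le2}\cF\|&\lesssim Y^p,\label{F1}\\
\|\varpi Z^{\le2}\cF\|&\lesssim t^{-\frac{11}{10}}(E+Y)^p,\label{F2}\\
t^{\frac32}\|Z^{\le2}\cR_0\|
+\|\varpi\tau^{\frac54}\rho^{\frac12}Z^{\le2}(\cR_1+\cR_2)\|
&\lesssim\varepsilon+(\varepsilon+E)E.\label{R}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{Fp} and \eqref{ptwise},
\[
|Z^{\le2}\cF|\lesssim|\phi|^{p-1}|Z^{\le2}\phi|+|\phi|^{p-2}|Z\phi|^2
+|\phi|^p|Z^{\le2}h| .
\]
On a cell, we apply \eqref{Linf} to $\phi$ and \eqref{Lq} with $q=4$ to
$Z\phi$. Since $\tau^{-1}\rho^{-1/2}[h]_2\lesssim t^{-1/2}E\lesssim1$, this
yields
\[
[\cF]_2\lesssim(\tau\rho^{\frac12})^{1-p}[\phi]_2^p
=\tau^{1-p}\rho^{-\frac12}(\rho^{-s}[\phi]_2)^p .
\]
Summing over the cells proves \eqref{F1}, and it proves \eqref{F2} where
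$r\le t$. Where $r\ge t$, we have $\varpi=\rho$. There we instead use
$[\phi]_2\lesssim\varpi E_\cC$ and
$\varpi(\tau\rho^{1/2})^{1-p}\lesssim\tau^{(5-3p)/2}\le t^{-11/10}$.

The function $Z^{\le2}\cR_0$ is $O(\varepsilon t^{-3})$ and is supported in the
ball. By \eqref{Zgain} and \eqref{ptwise},
$|\partial w|\lesssim\tau^{-1/4}\rho^{-1}$. It follows that
$[\cR_1]_2\lesssim\varepsilon\tau^{-2}E_\cC$ and, using \eqref{prod}, that
\[
[\cR_2]_2\lesssim\tau^{-\frac14}[\partial w\otimes\partial w]_2
+[h]_2\|\partial w\|_{L^\infty(\cC)}^2
\lesssim\tau^{-\frac54}\rho^{-\frac12}E\,E_\cC .
\]
With \eqref{cells}, this gives \eqref{R}.
\end{proof}

We next consider the metric component that multiplies two transversal
derivatives.

\begin{lemma}
Let $\lambda_J=(h_J)_{\ell\ell}$. Then
\begin{align}
\sup_{r\ge t/2}\rho^{-1}\|\lambda_J(t,r\cd)\|_{L^{16/7}(\Sp)}
&\lesssim t^{-\frac65}\tilde E,\qquad|J|\le2,\label{lam2}\\
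\|\rho^{-1}\lambda_J\|_{L^\infty}+\|\partial_th_{\ell\ell}\|_{L^\infty}
&\lesssim t^{-\frac65}\tilde E,\qquad|J|\le1.\label{lam1}
\end{align}
\end{lemma}

\begin{proof}
Let $r\ge t/2$. By \eqref{gaugeJ}, $|\partial_r\lambda_J|\lesssim|\db h_J|$.
Integrating from infinity gives
\[
\|\lambda_J(t,r\cd)\|_{L^2(\Sp)}
\lesssim D\Bigl(\int_r^\infty\frac{\rho\,dr'}{\varpi^2r'^2}\Bigr)^{\frac12}
\lesssim\rho\,t^{-\frac32}(\log2t)^{\frac12}\tilde E .
\]
By \eqref{trace}, the $L^4(\Sp)$ norm is $O(t^{-1/2}E)$. H\"older's inequality,
with weights $\frac34$ and $\frac14$, now proves \eqref{lam2}.

Since $\Omega\lambda_J=(\hat\Omega h_J)_{\ell\ell}$, the embedding
$W^{1,16/7}(\Sp)\subset L^\infty$ bounds the first term of \eqref{lam1} for
$r\ge t/2$. On the ball, where $\rho\approx t$, we use \eqref{ptwise}. Finally,
\eqref{gaugeJ} and \eqref{Zgain} give
$|\partial_th_{\ell\ell}|\lesssim\tau^{-1}|Zh|\lesssim t^{-3/2}E$ in both
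regions.
\end{proof}

We can now describe the commuted equation.

\begin{proposition}\label{prop_comm}
For $|I|\le2$, we may write $Pw_I=\cM_I+\cB_I+\cE_I$, where
\begin{gather}
|\cM_I|\lesssim\frac\varepsilon t\sum_{|J|\le2}|\partial w_J|,\qquad
|\Pi\cM_I|\lesssim\frac\varepsilon t\sum_{|J|\le2}|\Pi\partial w_J|,\label{MI}\\
\Pi\cB_I=0,\qquad\|\varpi\cB_I\|\lesssim t^{-1}G^2,\label{BI}\\
\|\varpi\cE_I\|\lesssim t^{-\frac{11}{10}}
\bigl(\varepsilon+(\varepsilon+\tilde E)E+(E+Y)^p\bigr).\label{EI}
\end{gather}
\end{proposition}

\begin{proof}
We apply $\hat Z^I$ to \eqref{weq}. By Lorentz equivariance and homogeneity,
$Pw_I$ is a linear combination, with constant scalar coefficients, of
\[
(\hat Z^JB)\cdot\partial^2w_K,\qquad h_J\cdot\partial^2w_K,\qquad
N_0(\partial w_J,\partial w_K),\qquad\hat Z^J(\cR_0+\cR_1+\cR_2+\cF).
\]
Here $|J|+|K|\le2$, and $|K|\le1$ in the first two types. The terms of the
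first type form $\cM_I$. They satisfy \eqref{MI} because $\partial_\nu w_K$ is
itself some $w_{K'}$ with $|K'|\le2$. The terms of the last type satisfy
\eqref{EI} by \eqref{F2} and \eqref{R}.

For the other two types, we first observe that
\[
\cN=\tau^{-1}\bigl(|Z^{\le1}w||\partial Z^{\le2}w|+|Z^{\le2}w||\partial Z^{\le1}w|\bigr)
\]
is an admissible error. Indeed, \eqref{ptwise}, $\dot H^1\subset L^6$, and
\eqref{Lq} with $q=3$ give
\[
\|\varpi\cN\|\lesssim t^{-\frac32}E^2
+t^{-1}\|Z^{\le2}w\|_{L^6}\|\varpi\partial Z^{\le1}w\|_{L^3}
\lesssim t^{-\frac43}E^2 .
\]
On the ball, both types are $O(\cN)$ by \eqref{Zgain}. We may thus assume that
$r>t/2$.

By \eqref{split} and \eqref{Zgain},
\[
|h_J\cdot\partial^2w_K|\lesssim\rho^{-1}|\lambda_J||\partial Z^{\le|K|+1}w|+\cN .
\]
If $|J|\le1$, we apply \eqref{lam1}. If $|J|=2$, then $|K|=0$, and we use
\eqref{lam2}, H\"older's inequality on the sphere, and
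$H^1(\Sp)\subset L^{16}$. In both cases the contribution to \eqref{EI} is
$O(t^{-6/5}\tilde EE)$.

For $N_0(\partial w_J,\partial w_K)$, we use \eqref{null}. The product
$|\db w_J||\partial w_K|$ is $O(\cN)$ if $|J|\le1$. If $|J|=2$, then
\eqref{ptwise} shows that it contributes $O(t^{-1}DE)=O(t^{-3/2}\tilde EE)$.

The remaining terms, which are multiples of $(\ell^\alpha\ell^\beta,0)$, form
$\cB_I$. They are annihilated by $\Pi$. On a rescaled shell, \eqref{beta}
places $\beta_J$ in $H^1\subset L^6$ for $|J|\le1$, and then in
$W^{1,6}\subset L^\infty$ for $|J|=0$. Therefore
\[
\|\beta_J\beta_K\|_{L^2(\cC)}\lesssim
\tau^{-1}\rho^{-\frac12}\sum_{|I|\le2}\|\beta_I\|_{L^2(\cC)}^2 .
\]
Multiplying by $\varpi$ and summing over the shells gives \eqref{BI}.
\end{proof}

\subsection{Boundedness of the energy}
We apply Lemma \ref{lem_energy} to $f=w_I$ twice, each time with
$\vartheta\lesssim\varpi^2$. Splitting $H=B+h$ and using \eqref{lam1} and
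\eqref{ptwise}, we have
\[
\int\vartheta e_1\,dx\lesssim\frac\varepsilon t\int\vartheta|\partial w_I|_A^2\,dx
+t^{-\frac65}\tilde EE^2 .
\]
By \eqref{boot}, \eqref{Etilde}, and \eqref{EI},
\begin{equation}\label{errors}
\int_1^T\bigl(t^{-\frac65}\tilde EE^2+\|\varpi\cE_I\|E\bigr)\,dt
\lesssim\varepsilon\eta+\eta^3 .
\end{equation}

First, take $A=\chi(r/t)\Pi$ and $\vartheta=\varpi^2\rho^{-1/2}$. Then $\cB_I$
does not contribute. Here $|\partial A|\lesssim t^{-1}$, and $\partial_tA$ and
$\partial_rA$ are supported in the ball, where $\vartheta\approx t^{-1/2}$.
Thus
\[
\int\vartheta e_2\,dx\lesssim t^{-\frac54}E^2+t^{-1}DE
\lesssim t^{-\frac54}\tilde EE,
\]
whose integral in time is $O(\eta^2)$. Using \eqref{MI} and \eqref{errors}, we
get
\[
G^2(t)\lesssim\eta^2+\varepsilon\int_1^tG^2\,\frac{dt'}{t'} .
\]
For small $\varepsilon$, Gronwall's inequality gives
$G^2\lesssim\eta^2t^\delta$.

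Second, let $A$ be the identity, so that $e_2=0$. Take
$\vartheta=1+\rho^{-\delta}$ for $r\le t$ and $\vartheta=1+\rho^2$ for
$r\ge t$. Then $\vartheta\approx\varpi^2$ and
$\vartheta'\gtrsim t^{-\delta}\varpi^2\rho^{-1}$. Proposition \ref{prop_comm}
and \eqref{errors} yield
\[
E^2(t)+t^{-\delta}\int_1^tD^2\,dt'
\lesssim\varepsilon\eta+\eta^3+\int_1^t(\varepsilon E^2+G^2E)\,\frac{dt'}{t'}
\lesssim(\varepsilon\eta+\eta^3)t^{2\delta}.
\]
This improves the first two bounds in \eqref{boot}.

\subsection{Decay of the metric}
The bound for $|w|$ in \eqref{ptwise} is too weak inside the cone. We claim
that
\begin{equation}\label{metric}
|W|\lesssim\eta\tau^{-1+6\delta}.
\end{equation}
By \eqref{Zgain}, $[\partial^2w]_1\lesssim\rho^{-1}E_\cC$. Hence \eqref{prod}
gives
\[
[H\cdot\partial^2w]_1+[N_0(\partial w,\partial w)]_1
\lesssim\tau^{-1}\rho^{-\frac12}(\varepsilon+E)E_\cC .
\]
Combining this with \eqref{weq}, \eqref{F1}, and \eqref{R}, we see that
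\[
\|\tau\rho^{\frac12}Z^{\le1}\Box w\|
\lesssim\varepsilon+(\varepsilon+E)E+t^{2-p}Y^p\lesssim\eta t^{2\delta}.
\]
We apply \eqref{Hs} at regularity $\frac12-\delta$ and interpolate with the
energy. This shows that
\[
\|Z^Iw\|_{\dot H^{1/2+\delta}}+\|Z^Iw\|_{\dot H^1}\lesssim\eta t^{4\delta},
\qquad|I|\le1.
\]
For $r\ge t/2$, we interpolate between the two bounds in \eqref{trace}, with
weight $2\delta$ on the second. We obtain
$\|Z^{\le1}w(t,r\cd)\|_{L^q(\Sp)}\lesssim\eta t^{4\delta}r^{-1+2\delta}$ for
some $q>2$, and $W^{1,q}(\Sp)\subset L^\infty$. On the ball, we use
$\dot H^{1/2+\delta}\subset L^q$ with $q=3/(1-\delta)>3$, together with the
rescaled embedding $|w|\lesssim t^{-3/q}\|Z^{\le1}w\|_{L^q}$. This proves
\eqref{metric}.

\subsection{Boundedness of the scalar field}
Commuting \eqref{scalar} with $Z^I$, $|I|\le2$, preserves its divergence form.
That is,
\[
\Box Z^I\phi=f+\partial_\mu X^\mu,\qquad|f|\lesssim|Z^{\le2}\cF|,
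\]
where
\[
|X|\lesssim(|H|+\varepsilon\tau^{-1})|\partial Z^{\le2}\phi|
+|Z^{\le1}h||\partial Z^{\le1}\phi|+|Z^{\le2}h||\partial\phi| .
\]
We apply Proposition \ref{prop_L2}. The data terms are $O(\varepsilon)$. Since
$\frac12-s=\frac1p$, \eqref{F1} and \eqref{delta} give
\[
\int_1^T\|\tau^{\frac12-s+\delta}\rho^{\frac12}f\|\,dt
\lesssim\eta^p\int_1^\infty t^{1+\frac1p-p+(7p+1)\delta}\,dt\lesssim\eta^p .
\]
This is the step that requires $p>1+\sqrt2$.

By \eqref{metric}, the first term in the bound for $X$ has $L^2$ norm
$O(\eta^2t^{-1+7\delta})$. On a cell, we estimate the second term in
$L^6\times L^3$ by \eqref{Lq} and the third in $L^2\times L^\infty$ by
\eqref{Linf}. Both have $L^2(\cC)$ norm at most a constant times
\[
\tau^{-1}\rho^{-\frac12}[h]_2[\partial\phi]_1^{\frac12}[\partial\phi]_2^{\frac12}
\lesssim\tau^{-1}\rho^{\frac s2}E_\cC Y^{\frac12}E^{\frac12}.
\]
Here we used $[h]_2\lesssim\rho E_\cC$ and
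$[\partial\phi]_1\lesssim\rho^{-1}[\phi]_2\lesssim\rho^{s-1}Y$. The weight in
\eqref{L2} cancels the factor $\rho^{s/2}$. So \eqref{cells} gives
\[
\|(\varpi/\rho)^{\frac s2}X\|
\lesssim\eta^2t^{-1+7\delta}+t^{-1}E^{\frac32}Y^{\frac12}
\lesssim\eta^2t^{-1+7\delta}.
\]
We conclude that $Y(t)\lesssim(\varepsilon+\eta^2)t^{7\delta}$, which improves
the last bound in \eqref{boot}.

By continuity, \eqref{boot} holds on $[1,T_*)$. Together with \eqref{hardy}, it
controls the norms of the local theory, and so $T_*=\infty$. The pointwise
bounds of Theorem \ref{thm1} follow from \eqref{metric}, from \eqref{ptwise},
and from $|\phi|\lesssim\tau^{-1}\rho^{s-1/2}Y$, which is a consequence of
\eqref{Linf}. We also record that, by \eqref{Zgain},
\begin{equation}\label{good}
|\db W|\lesssim\eta\tau^{-\frac32+\delta}.
\end{equation}

\subsection{Completeness}
Parametrize a future inextendible causal geodesic by $t\in[t_0,\infty)$, and
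denote its velocity by $(1,v)$. If a dot denotes differentiation in the affine
parameter, then $\xi=-g_{0\beta}\dot x^\beta\approx\dot t$. It suffices to show
that $\xi$ is bounded.

We have
$g_{\alpha\beta}=m_{\alpha\beta}-H_{\alpha\beta}+\frac12m_{\alpha\beta}H^\mu{}_\mu+O(H^2)$.
Hence \eqref{gauge} gives
$|\ell^\alpha\ell^\beta\partial_tg_{\alpha\beta}|\lesssim|\db H|+|H||\partial H|\lesssim t^{-5/4}$.
The geodesic equation
$\dot\xi=-\frac12\partial_tg_{\alpha\beta}\dot x^\alpha\dot x^\beta$ then
implies
\[
\Bigl|\frac{d}{dt}\log\xi\Bigr|
\lesssim t^{-\frac54}+|v-\omega|\tau^{-1+\delta}\rho^{-\frac12}
\lesssim t^{-\frac54}+t^{-\frac14}\rho^{-\frac54}|v-\omega|^2 .
\]
Because the curve is causal, $|v-\omega|^2\le2\frac d{dt}(t-r)+C|H|$. The
function $t^{-1/4}|H|$ is integrable by \eqref{metric}. The integrals of
$t^{-1/4}\rho^{-5/4}\frac d{dt}(t-r)$ are uniformly bounded, as one sees by
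integrating by parts, since $\rho^{-5/4}$ has a bounded primitive in $t-r$.
Thus $\xi$ is bounded, and Theorem \ref{thm1} is proved.

\section{Proof of Theorem \ref{thm2}}\label{sec_sharp}

In the coordinates \eqref{bondi}, we have $a=b=1$ at $r=0$, and \eqref{main}
implies
\begin{equation}\label{ab}
\partial_r\log a=\tfrac12r(\partial_r\phi)^2,\qquad\partial_r(rb)=a(1-r^2V),
\end{equation}
\begin{equation}\label{Pphi}
\cP\phi:=2r\partial_u\partial_r(r\phi)-\partial_r(r^2b\,\partial_r\phi)=ar^2F(\phi).
\end{equation}
Consider first a spherically symmetric solution from Theorem \ref{thm1}. Along
an outgoing cone, \eqref{ptwise}, \eqref{metric}, and \eqref{good} show that
the area radius grows at a rate close to one and that
$|\partial_r\phi|\lesssim\varepsilon\tau^{-3/2+\delta}$. Also
$r^2|V|\lesssim\varepsilon\tau^{-1/2}$. Integrating \eqref{ab} gives
$|a-1|+|b-1|\lesssim\varepsilon(1+u)^{-1/2}$, so such solutions disperse.

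We now assume the hypotheses of Theorem \ref{thm2}. They imply $F'(0)=0$, and
so $|\phi V|\lesssim\phi^4$. Fix a nonzero radial function
$0\le f\in C_c^\infty(\{r<1\})$, and take
\[
\phi_{(0)}=0,\quad\phi_{(1)}=\varepsilon f,\quad k_{(0)}=0,\quad
g_{(0)}=\frac{dr^2}{1-2\mu/r}+r^2d\omega^2,\quad
\mu=\frac{\varepsilon^2}4\int_0^rf^2y^2\,dy .
\]
These data solve the constraints and are Schwarzschild for $r\ge1$, with
$M=\mu(1)$. In a radial coordinate that equals $r-M$ for large $r$, the left
side of \eqref{data} is $O(\varepsilon)$. For small $\varepsilon$, the cone
$u=0$ meets the initial slice near $r=2$, so $\phi(0,\cd)$ is compactly
supported. We suppose that the solution remains in the weak field regime.

\subsection{A lower bound}
Let $v$ be constant along the incoming rays $dr/du=-b/2$, with $v=r$ at $u=0$.
In the coordinates $(u,v)$, the function $\psi=r\phi$ satisfies
\[
\partial_u\partial_v\psi+Q\psi=\tfrac12ar(F+\phi V)\,\partial_vr,\qquad
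Q=\frac{a-b}{2r^2}\,\partial_vr .
\]
The right side is nonnegative if $c_0$ is small. Consider the strip
$0\le u\le3$, $v\ge R_0$, where $R_0$ is large. There $\psi(0,v)=0$, and
$\iint|Q|\,du\,dv\lesssim R_0^{-1}$ by \eqref{weak}. Iterating the
corresponding Volterra equation shows that the Riemann function is
$1+O(R_0^{-1})$. In particular, it is positive, and so
\[
\psi(u,v)\ge\psi(u,R_0)-CR_0^{-1}\int_0^3|\partial_u\psi(u',R_0)|\,du' .
\]
As $\varepsilon\to0$, the local theory shows that $g\to m$ and that
$\phi/\varepsilon$ tends to the free wave with data $(0,f)$, in $C^1$ on
compact sets. Hence $\varepsilon^{-1}\psi(u,R_0)$ converges in $C^1([0,3])$ to
$\frac12\int_{|u-2|}^\infty yf(y)\,dy$, which is positive at $u=2$. We fix
$R_0$ large and then take any sufficiently small $\varepsilon$. This gives
$\psi\gtrsim\varepsilon$ for $u$ near $2$ and all $r\ge R_0$. From now on,
constants may depend on the solution. We have shown that
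\begin{equation}\label{lower}
\int_0^3\!\int_0^Tr^2|\phi|^p\,dr\,du\gtrsim T^{3-p}\qquad\text{for large }T.
\end{equation}

\subsection{An upper bound}
Let $\zeta(u,r)\ge0$ be smooth and compactly supported in $[0,\infty)^2$.
Integrating \eqref{Pphi} by parts gives
\begin{equation}\label{test}
\iint ar^2F(\phi)\zeta\,dr\,du=\iint\phi\,\cP\zeta\,dr\,du
+2\int_{u=0}r\phi\,\partial_r(r\zeta)\,dr,
\end{equation}
and \eqref{ab} shows that
\begin{equation}\label{Pzeta}
\cP\zeta=r(2\partial_u\partial_r-b\,\partial_r^2)(r\zeta)
-r(a-b-ar^2V)\partial_r\zeta .
\end{equation}
Because of \eqref{weak}, a limiting argument permits the choice
$\zeta=(1+(u+r)/T)^{-5}$ with $T\ge1$. Then
$|\cP\zeta|\le C(r/T+r^2|V|)\zeta$ with an absolute constant, and the last term
in \eqref{test} is $O(1)$.

If $c_0$ is small, depending only on $V$, the term containing $|\phi V|$ can be
absorbed into the left side of \eqref{test}. For the other term, Young's
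inequality gives
\[
|\phi|r/T\le\gamma r^2|\phi|^p+C_\gamma r^{2-p'}T^{-p'},\qquad p'=\frac p{p-1},
\]
for any $\gamma>0$. It follows that
\begin{equation}\label{upper}
\int_0^T\!\!\int_0^Tr^2|\phi|^p\,dr\,du\lesssim T^{4-2p'},\qquad T\ge1.
\end{equation}
When $p<1+\sqrt2$, we have $4-2p'<3-p$. So \eqref{upper} contradicts
\eqref{lower}, which settles this case.

\subsection{The critical power}
Let $p=1+\sqrt2$, so that $3-p=4-2p'=1/p'$. We assume in addition that
\eqref{disperse} holds, and we set $e(u)=\sup_r(|a-1|+|b-1|)$. Choose a smooth
nonincreasing $\Theta$ with $\Theta(y)=2-y$ for $y\le1$ and $\Theta(y)=0$ for
$y\ge3$. For large $U$ and $T\ge2U$, we use
\[
\zeta=\frac Ur\Bigl[\Theta\Bigl(\frac uU\Bigr)-\Theta\Bigl(\frac{u+2r}U\Bigr)\Bigr]
\Bigl(1-\chi\Bigl(\frac r{4T}\Bigr)\Bigr).
\]
This function is nonnegative, is supported where $u\le3U$ and $r\le2T$, and
equals $2$ where $u+2r\le U$. For $r\le T$ it is a free wave, in the sense that
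$(2\partial_u\partial_r-\partial_r^2)(r\zeta)=0$. Hence \eqref{Pzeta} gives
\[
|\cP\zeta|\lesssim\mathbf 1_{\{T\le r\le2T\}}
+\bigl(e(u)+r^2|V|\bigr)\frac{rU}{(U+r)^2}.
\]

We claim that the second term contributes $o(U^{1/p'})$ to \eqref{test} as
$U\to\infty$, uniformly in $T$. We split the integral into the pieces
$r\le R=U$ and $R/2\le r\le R$, where $R=2^jU$ and $j\ge1$. By H\"older's
inequality and \eqref{upper}, the part with $e$ contributes at most a constant
times
\[
\sum_R\frac UR\,R^{\frac{3-p}p}R^{\frac1{p'}-\frac2p}\|e\|_{L^{p'}(0,3U)}
\lesssim\|e\|_{L^{p'}(0,3U)}=o(U^{1/p'}).
\]
Next, for any $\gamma>0$, we have $|\phi V|\le\gamma|\phi|^p$ outside a compact
set. So the part with $V$ is bounded by
$C_\gamma+C\gamma\sum_R(U/R)R^{1/p'}\le C_\gamma+C'\gamma U^{1/p'}$. This
proves the claim.

By \eqref{lower}, the left side of \eqref{test} is $\gtrsim U^{1/p'}$. With
$\Phi(u)=\int_T^{2T}|\phi|\,dr$, we conclude that
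\[
\int_0^{3U}\Phi\,du\gtrsim U^{1/p'},\qquad U_0\le U\le T/2,
\]
where $U_0$ is independent of $T$. Hardy's inequality on the half line,
H\"older's inequality, and \eqref{upper} now give
\[
\log\frac T{3U_0}
\lesssim\int_{3U_0}^T\Bigl(\frac1y\int_0^y\Phi\,du\Bigr)^pdy
\lesssim\int_0^T\Phi^p\,du
\lesssim T^{p-3}\int_0^T\!\!\int_T^{2T}r^2|\phi|^p\,dr\,du\lesssim1 .
\]
This fails for large $T$, and the proof of Theorem \ref{thm2} is complete.

\end{document}
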